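# Product structure and rigidity of conditional measures for smooth $\mathbb Z^d$-actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown, Rodriguez Hertz and Wang proved that the entropy of a smooth $\mathbb Z^d$-action is the sum of its entropies along coarse Lyapunov foliations. They asked whether the unstable conditional measures are themselves products. We prove that they are, exactly and on whole leaves, under the hypotheses of their theorem. As an application, for $C^\infty$ actions, if the opposite of a coarse exponent carries no entropy, then the conditional measures along that exponent are smooth measures on submanifolds. Multiplicities, resonances and zero exponents are allowed.

## 1. Known results and new results

Let $\alpha$ be an action of $\mathbb Z^d$ on a manifold $M$, with an ergodic invariant probability measure $\mu$, satisfying the standing hypotheses of [BRW, §3.1]. These hold for every action by $C^{1+\beta}$ diffeomorphisms of a closed manifold.

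Let $E_\lambda$ be the Oseledets space of a Lyapunov functional $\lambda$. A *coarse exponent* $\chi$ is a class of nonzero functionals under positive proportionality. The bundle $E^\chi=\bigoplus_{\lambda\in\chi}E_\lambda$ is tangent to a measurable foliation $\mathcal W^\chi$. We write $\mathcal W^u_n$ for the unstable foliation of $\alpha(n)$, and $\vee$ for common refinement.

Fix an $\alpha$-invariant measurable partition $\eta$ and an $\alpha$-invariant measurable foliation $\mathcal F$ that is *tame* [BRW, Definition 4.3]. The reader may take both to be trivial. The main theorem of [BRW], Theorem 13.1, states that
$$h_\mu(\alpha(n)\mid\mathcal F\vee\eta)=\sum_{\chi(n)>0}h_\mu(\alpha(n)\mid\mathcal F\vee\mathcal W^\chi\vee\eta).\tag{1}$$
After their Corollary 13.2, the authors ask whether the unstable conditional measures are necessarily products of the coarse ones.

### Previous results

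- For diagonalizable actions on homogeneous spaces, the product structure is due to Einsiedler–Katok [EK] and Lindenstrauss [Li].
- For nonlinear actions, Katok and Rodriguez Hertz [KR] proved holonomy invariance of the conditional measures along $\mathcal W^\chi$ when $\mu$ is hyperbolic and $\chi$ is a simple exponent proportional to no other.
- Invariance principles give product structures for partially hyperbolic maps with compact or quasi-isometric center [TY, CP]. For general diffeomorphisms there are asymptotic product estimates, with subexponential errors [BPS, BO].
- Kalinin, Katok and Rodriguez Hertz [KKR] proved that the conditional measures along $\mathcal W^\chi$ are atomic or absolutely continuous, under the assumptions on $\mu$ and $\chi$ just quoted from [KR]. Higher-dimensional versions are known for algebraic actions [KSp, EL].

### New results

The *leafwise measure* $m_x$ of a foliation is a locally finite measure on the leaf of $x$, defined up to a scalar. Its normalized restrictions to plaques are the conditional measures of $\mu$ given the plaque and $\eta$. We write $\propto$ for proportionality.

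Call a set $I$ of coarse exponents *complete* if $I=\{\chi:\chi(n)>0\text{ for all }n\in S\}$ for some finite nonempty $S\subset\mathbb Z^d$. Singletons are complete. The foliation $\mathcal F^I=\mathcal F\vee\bigvee_{n\in S}\mathcal W^u_n$ is invariant and tame, depends only on $I$, and is tangent to $T\mathcal F\cap\bigoplus_{\chi\in I}E^\chi$ [BRW, §§4, 14.1]. Denote its leaves by $F^I(x)$ and its leafwise measures by $m^I_x$.

**Theorem A (product structure of measures).**

(a) *Let $I=J\sqcup K$, with $I,J,K$ complete. There is a conull set $X$ with the following properties.*

- *If $y,z\in X$ lie in one leaf of $\mathcal F^I$, then $F^J(y)\cap F^K(z)$ is a single point $[y,z]$.*
- *For $x\in X$, the map $\Phi_x(w)=([x,w],[w,x])$ is injective on $F^I(x)\cap X$, and*
$$(\Phi_x)_*m^I_x\ \propto\ m^J_x\times m^K_x.$$
- *If $x,y\in X$ lie in one leaf of $\mathcal F^I$ and one atom of $\eta$, then the holonomy $w\mapsto[x,w]$ carries $m^J_y$ to a multiple of $m^J_x$.*

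(b) *For every $n$, the set $I=\{\chi:\chi(n)>0\}$ can be ordered as $\chi_1,\dots,\chi_l$ so that iterating (a) identifies $m^I_x$ with a multiple of $m^{\chi_1}_x\times\dots\times m^{\chi_l}_x$, for almost every $x$.*

This answers the question in [BRW]. The proof combines (1) with the following criterion for a single map, a foliated analogue of Berg's theorem on additive entropy [Be]. The case $d=1$ is allowed.

**Theorem B.** *Let $g=\alpha(n)$. Let $\mathcal W$ and two subfoliations $\mathcal W^1,\mathcal W^2$ be invariant, tame and expanded by $g$, with $T\mathcal W=T\mathcal W^1\oplus T\mathcal W^2$. Define $\Phi_x$ as above, using $[y,z]=W^1(y)\cap W^2(z)$. Then*
$$h_\mu(g\mid\mathcal W\vee\eta)\ge h_\mu(g\mid\mathcal W^1\vee\eta)+h_\mu(g\mid\mathcal W^2\vee\eta),$$
*and the following are equivalent.*

(i) *Equality holds.*

(ii) *For almost every $x$, $(\Phi_x)_*m_x$ is absolutely continuous with respect to some product of $\sigma$-finite measures.*

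(iii) *For almost every $x$, $(\Phi_x)_*m_x\propto m^1_x\times m^2_x$.*

In the next two statements $\mathcal F$ and $\eta$ are trivial.

**Theorem C (rigidity).** *Suppose $\alpha$ acts by $C^\infty$ diffeomorphisms of a closed manifold. Let $\chi$ be a coarse exponent. Assume that $-\chi$ is not a coarse exponent, or that $h_\mu(\alpha(n)\mid\mathcal W^{-\chi})=0$ for some $n$ with $\chi(n)<0$.*

*Then, for almost every $x$, $m^\chi_x$ is a smooth positive density on a smooth closed submanifold $O(x)$ of $W^\chi(x)$, possibly a point. With $k_\lambda=\dim(T_xO(x)\cap E_\lambda)$,*
$$h_\mu(\alpha(n)\mid\mathcal W^\chi)=\sum_{\lambda\in\chi}k_\lambda\lambda(n)\qquad\text{whenever }\chi(n)>0.$$

Here "closed submanifold" means closed as a subset of the leaf.

**Corollary D.** *Suppose $\alpha$ is a $C^\infty$ action on a closed manifold and no two nonzero Lyapunov functionals are negatively proportional. Then*
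$$h_\mu(\alpha(n))=\sum_{\lambda\ne0}k_\lambda\max\{\lambda(n),0\},\qquad\sum_{\lambda\ne0}k_\lambda\lambda=0,$$
*with integers $0\le k_\lambda\le\dim E_\lambda$.*

*If, in addition, some element has positive entropy and no nonempty proper subfamily of the functionals, counted with multiplicity, sums to zero, then $\mu$ is absolutely continuous.*

For $C^\infty$ actions this contains the main $\mathbb Z^d$ theorem of [KKR], which concerns $d+1$ functionals in general position.

The earlier proofs of exact product structure control the distortion along one of the foliations. Ours does not. A counting inequality for rectangles turns (i) into absolute continuity, and an invariant cross-ratio then forces the density to factor.

## 2. Preliminaries

We write $\mu^\zeta_x$ for conditional measures, $\zeta\le\zeta'$ when $\zeta'$ is finer, and $S_N\phi=\sum_{j=0}^{N-1}\phi\circ g^j$. A partition $\zeta$ is *increasing* if $g^{-1}\zeta\ge\zeta$. A *section* of $\zeta$ is a measurable choice of a point $s(x)\in\zeta(x)$ that is constant on atoms.

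Throughout, $X$ is an invariant conull Borel set, shrunk when necessary, on which all our objects are Borel. We do not assume that $g$ is ergodic.

For an invariant tame foliation $\mathcal W$ expanded by $g$, we use two standard facts [BRW, §§5.3, 8.2, 12, 14.3].

**(F1)** Each $x\in X$ has a plaque $V(x)$, an embedded $C^1$ disc depending measurably on $x$, with $g^{-1}V(x)\subset V(g^{-1}x)$. The leaves
$$W(x)=\bigcup_{k\ge0}g^kV(g^{-k}x)$$
are equal or disjoint. They are manifolds in which $V(x)$ is a neighbourhood of $x$. For $w\in W(x)$, the plaque distance from $g^{-k}w$ to $g^{-k}x$ tends to zero, locally uniformly in $w$. (If $\alpha$ has singularities, we take this increasing union as the definition of the leaf.)

**(F2)** There is an increasing measurable partition $\hat\xi$ such that $g^{-N}\hat\xi$ increases to the partition into points. The atom $\hat\xi(x)$ is a neighbourhood of $x$ in $W(x)$, contained in a compact embedded disc of that leaf. Moreover,
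$$h_\mu(g\mid\mathcal W\vee\eta)=H(g^{-1}\hat\xi\mid\hat\xi\vee\eta)<\infty.$$

By recurrence, the atoms $(g^k\hat\xi)(x)$ exhaust $W(x)$. The measure $m_x$ is obtained by patching the conditional measures of $g^k\hat\xi\vee\eta$. Thus $m_y\propto m_x$ for $y\in W(x)\cap\eta(x)\cap X$.

**Lemma 1.** *Let $\zeta\le\zeta'$ be measurable partitions of $X$ such that each atom of $\zeta$ contains countably many atoms of $\zeta'$. Then $\mu^{\zeta'}_x$ is a normalized restriction of $\mu^\zeta_x$. If both partitions are increasing, then $H(g^{-1}\zeta\mid\zeta)=H(g^{-1}\zeta'\mid\zeta')$.*

*Proof.* The function $u(x)=-\log\mu^\zeta_x(\zeta'(x))$ is finite almost everywhere, which gives the first statement. The chain rule for conditional information gives
$$u+I(g^{-1}\zeta'\mid\zeta')=I(g^{-1}\zeta'\mid\zeta)=I(g^{-1}\zeta\mid\zeta)+u\circ g.$$
Take Birkhoff averages, and use that $u\circ g^N/N\to0$ in measure. ∎

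A leaf contains only countably many disjoint open sets. Applying Lemma 1 to common refinements shows the following. If $\zeta$ is any measurable partition whose atoms are leafwise neighbourhoods of their points in $X$, then the conditional measures of $\zeta\vee\eta$ are normalized restrictions of $m_x$. If $\zeta$ is also increasing, it can replace $\hat\xi$ in the entropy formula of (F2).

Now assume the hypotheses of Theorem B, and take $\hat\xi$ for $\mathcal W$.

**Lemma 2.** *If $y,z\in X$ lie in one leaf of $\mathcal W$, then $W^1(y)\cap W^2(z)$ is a single point $[y,z]$. This bracket is Borel and $g$-equivariant.*

*Call a Borel set $E\subset X$ **small** if $[y,z]\in\hat\xi(y)$ whenever $y,z\in E$ and $\hat\xi(y)=\hat\xi(z)$. There is a countable family of small sets with this property: for all $y,z\in X$ in one leaf, some pair $g^{-k}y,g^{-k}z$ lies in one member of the family and one atom of $\hat\xi$.*

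*Proof.* By (F2), $\hat\xi(x)$ and $V(x)$ coincide in some ball of $M$ around $x$. Shrink the ball so that, inside it, the plaques of $\mathcal W^1,\mathcal W^2$ through $x$ lie in $V(x)$. Choose increasing compact Lusin sets $\Lambda_l$, with $\mu(\Lambda_l)\to1$, on which the radii of these balls are bounded below and all three plaque families vary continuously in $C^1$.

By uniform transversality there are $\delta_l,\delta'_l>0$ with the following property. If $y,z\in\Lambda_l$ lie in one atom and $d(y,z)<\delta'_l$, then the $\delta_l$-discs about $y$ in $W^1(y)$ and about $z$ in $W^2(z)$ lie in $\hat\xi(y)$ and meet exactly once.

We may assume that each point of $X$ visits $\Lambda_l$ with backward frequency greater than $1/2$, for all large $l$. Two points $y,z$ of one leaf then visit some $\Lambda_l$ simultaneously at arbitrarily large negative times. At large such times they are close and lie in one atom. This gives an intersection point. Any two intersection points eventually lie in the $\delta_l$-discs, so they coincide. The bracket is continuous on the close pairs above, hence Borel by equivariance.

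Finally, cover each $\Lambda_l$ by finitely many relatively open sets of diameter less than $\delta'_l$. Their traces on $X$ are small. The last assertion follows by using a Lebesgue number of the cover. ∎

Borel subsets of small sets are small. The map $\Phi_x$ is injective, because $\Phi_x(w)$ determines $W^1(w)$ and $W^2(w)$.

The next lemma is an integrated variant of Atkinson's recurrence theorem [At].

**Lemma 3.** *If $\psi\in L^1$ and $S_N\psi/N\to0$ almost everywhere, then every measurable set $E$ satisfies*
$$\limsup_{N\to\infty}\int_{E\cap g^{-N}E}e^{-S_N\psi}\,d\mu\ge\tfrac12\mu(E)^3.$$

*Proof.* Assume $\mu(E)>0$ and call the integral $t_N$. Fix $q\ge1$. Let $j(x)$ be the first return time of $g^q$ to $E$, and let $E^*$ be the $g^q$-saturation of $E$. Kac's formula and the ergodic theorem for $g^q$ give
$$\int_Ej\,d\mu\le1,\qquad\int_ES_{qj(x)}\psi(x)\,d\mu=\int_{E^*}S_q\psi\,d\mu=0.$$
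The average of $\log j$ on $E$ is at most $-\log\mu(E)$. By Jensen's inequality,
$$\mu(E)^3\le\int_Ej^{-2}e^{-S_{qj}\psi}\,d\mu\le\sum_{j\ge1}j^{-2}t_{qj}\le2\sup_{N\ge q}t_N.\qquad∎$$

## 3. Proof of Theorem B

### Notation

On $X$, put $\xi=\xi^0=\hat\xi\vee\eta$ and $\xi_N=g^{-N}\xi$ for $N\in\mathbb Z$. For $i=1,2$, put $\xi^i(x)=\xi(x)\cap W^i(x)$. If $s$ is a section of $\xi$, then the atoms of $\xi^1$ and $\xi^2$ are the fibres of
$$y\mapsto(s(y),[y,s(y)])\qquad\text{and}\qquad y\mapsto(s(y),[s(y),y]).$$
So these partitions are measurable. Also $g^{-N}\xi^i=\xi^i\vee\xi_N$ for $N\ge0$.

The functions $r_{i,N}(x)=\mu^{\xi^i}_x(\xi_N(x))$, for $i=0,1,2$, are therefore positive multiplicative cocycles. By §2, the three entropies in Theorem B are $h_i=-\int\log r_{i,1}\,d\mu$. Put
$$\phi=\log\frac{r_{1,1}r_{2,1}}{r_{0,1}},\qquad\bar\phi=\lim_N\frac{S_N\phi}{N}.$$
Then
$$e^{S_N\phi}=\frac{r_{1,N}r_{2,N}}{r_{0,N}},\qquad\int\bar\phi\,d\mu=h_0-h_1-h_2.$$

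Choose Borel maps $\pi_1,\pi_2:X\to[0,1)$ whose fibres are the atoms of $\xi^1,\xi^2$. Set $\Pi(y,z)=(\pi_1y,\pi_2z)$ and $\pi(x)=\Pi(x,x)$. For an atom $C$ of $\xi$, let $\mu_C$ be its conditional measure and let $p_i^C=(\pi_i)_*\mu_C$. Define
$$\mathbb P_N=\int\mu_x^{\xi_N}\times\mu_x^{\xi_N}\,d\mu(x),\qquad\nu=\Pi_*\mathbb P_0=\int p_1^{\xi(x)}\times p_2^{\xi(x)}\,d\mu(x).$$
For $k\le N$, the measure $\mathbb P_N$ is equivalent to the restriction of $\mathbb P_k$ to pairs lying in one atom of $\xi_N$.

Condition (ii) is equivalent to
$$\pi_*\mu\ll\nu.\tag{2}$$
Indeed, either coordinate determines $C$, so (2) says that $\pi_*\mu_C\ll p_1^C\times p_2^C$ for almost every $C$. On $C$, the coordinates of $\Phi_x$ are relabellings of $\pi_2,\pi_1$. A finite measure that is absolutely continuous with respect to some product is absolutely continuous with respect to the product of its marginals. Hence (ii) implies (2). Conversely, (2) and invariance give absolute continuity on every $\xi_{-k}(x)$. Taking countable convex combinations of the marginals gives (ii).

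Finally, fix a level of dyadic squares in $[0,1)^2$, and let $\mathcal Q$ be their preimage partition under $\pi$. Martingale convergence gives
$$\mu_x^{\xi_N}(\mathcal Q(x))\to1\quad\text{almost everywhere as }N\to\infty.\tag{3}$$

### Step 1. Disjoint rectangles

This step is modelled on the entropy inequality for partitions into combinatorial rectangles [KRV].

Let $E$ be small, $N\ge0$, and $B\subset g^{-N}E$ Borel. We claim that the rectangles
$$\pi_1(a\cap B)\times\pi_2(a\cap B),\qquad a\in\xi_N,\tag{4}$$
are pairwise disjoint. Suppose $\Pi(y,z)=\Pi(y',z')$, with $y,z\in a\cap B$ and $y',z'\in a'\cap B$. Then $\eta(y)=\eta(y')$ and $[y,z]=[y',z']$. By smallness, $g^N[y,z]$ lies in both $\hat\xi(g^Ny)$ and $\hat\xi(g^Ny')$. So $a=a'$.

For $a\subset C$, disintegration over $\xi^i$ gives
$$(\pi_i)_*\big(1_{a\cap B}\,r_{i,N}^{-1}\,\mu_C\big)\le p_i^C|_{\pi_i(a\cap B)},\qquad i=1,2.\tag{5}$$
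Since $r_{0,N}=\mu_C(a)$ on $a$, Hölder's inequality with three factors yields
$$\int_{a\cap B}e^{-S_N\phi/3}\,d\mu_C\le\Big(\mu_C(a)\cdot\mu_C(a\cap B)\cdot p_1^C(\pi_1(a\cap B))\,p_2^C(\pi_2(a\cap B))\Big)^{1/3}.$$
Sum over $a$ and integrate over $C$, using Hölder again. If a Borel set $\Delta$ contains all the rectangles (4), we obtain
$$\int_Be^{-S_N\phi/3}\,d\mu\le\mu(B)^{1/3}\nu(\Delta)^{1/3}.\tag{6}$$

We also need a two-point version. Let $\mathbb P_N^E$ be the restriction of $\mathbb P_N$ to $g^{-N}E\times g^{-N}E$, and put
$$\Theta_N(y,z)=\frac{r_{0,N}(y)}{r_{1,N}(y)\,r_{2,N}(z)}.$$
Multiply the two inequalities (5) with $B=g^{-N}E$, sum over $a$, and integrate over $C$. Disjointness gives
$$\Pi_*(\Theta_N\,\mathbb P_N^E)\le\nu.\tag{7}$$

By (6), the series $\sum_NN^{-2}1_E(g^Nx)e^{-S_N\phi(x)/3}$ converges almost everywhere. Almost every forward orbit visits some member of our countable family of small sets infinitely often. Hence $\bar\phi\ge0$ almost everywhere. This proves the entropy inequality, and shows that (i) is equivalent to $\bar\phi=0$.

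### Step 2. Equality implies absolute continuity

Suppose that $\bar\phi=0$ but (2) fails. Small sets cover almost all of $X$, so there is a small set $E$ with $\mu(E)>0$ and $\nu(\pi E)=0$.

Given $\varepsilon>0$, choose a finite union $\Delta$ of dyadic squares of one level such that
$$\nu(\Delta)<\varepsilon,\qquad\mu(E\setminus\pi^{-1}\Delta)<\varepsilon.$$
Let $B_N$ consist of the points $x\in E\cap g^{-N}E\cap\pi^{-1}\Delta$ with $\mu_x^{\xi_N}(\mathcal Q(x))>1/2$. Points of $B_N$ in one atom of $\xi_N$ map to the same square. So $\Delta$ contains all the rectangles (4) for $B_N$.

By (3), the rest of $E\cap g^{-N}E$ has measure less than $\varepsilon$ for large $N$. Apply (6) to $B_N$, and to this remainder with the whole unit square in place of $\Delta$. This gives
$$\limsup_N\int_{E\cap g^{-N}E}e^{-S_N\phi/3}\,d\mu\le2\varepsilon^{1/3}.$$
For small $\varepsilon$ this contradicts Lemma 3. Thus (i) implies (ii).

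### Step 3. Absolute continuity implies equality

From now on assume $\pi_*\mu=f\nu$, and put $D=f\circ\pi$. Then $0<D<\infty$ almost everywhere, and $\pi_*(D^{-1}\mu_C)\le p_1^C\times p_2^C$.

On an atom $a\subset C$ of $\xi_N$, the function $r_{i,N}$ is the conditional probability of $a$ given $\pi_i$. That conditional probability has $p_i^C$-integral $\mu_C(a)$. Hence
$$\int_ae^{S_N\phi}D^{-1}\,d\mu_C\le\frac{\mu_C(a)^2}{\mu_C(a)}=\mu_C(a),$$
and so
$$\int e^{S_N\phi}D^{-1}\,d\mu\le1.\tag{8}$$
Summing with weights $N^{-2}$ gives $\bar\phi\le0$. Thus (ii) implies (i).

### Step 4. The density factors

For $\mathbb P_0$-almost every pair define
$$\kappa_0(y,z)=\frac{f(\Pi(y,z))\,f(\Pi(z,y))}{D(y)D(z)}.$$
We first show that, for every small $E$ and every $\varepsilon>0$,
$$\mathbb P_N^E\{|\kappa_0-1|>\varepsilon\}\to0\qquad(N\to\infty).\tag{9}$$

For pairs in one atom of $\xi_N$,
$$\Theta_N(y,z)^{-1}=\Theta_N(z,y)\,e^{S_N\phi(y)}\,e^{S_N\phi(z)}.$$
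The three factors on the right are tight under $\mathbb P_N^E$, uniformly in $N$. For the first, use (7) and symmetry. For the other two, use (8) and the fact that both marginals of $\mathbb P_N$ are $\mu$. By (7), for Borel $A$ and $L>0$,
$$\mathbb P_N^E(\Pi^{-1}A)\le L\nu(A)+\mathbb P_N^E\{\Theta_N^{-1}>L\}.$$
So the measures $\Pi_*\mathbb P_N^E$ are uniformly absolutely continuous with respect to $\nu$.

Given $\delta>0$, choose a dyadic step function $f'$ so close to $f$ in $L^1(\nu)$ that $A=\{|f-f'|>\delta\}$ has measure less than $\delta$ for $\pi_*\mu$ and for every $\Pi_*\mathbb P_N^E$. By (3), with $\mathbb P_N$-probability tending to one, the four points
$$\pi y,\quad\pi z,\quad\Pi(y,z),\quad\Pi(z,y)$$
lie in one square on which $f'$ is constant. Outside a set of $\mathbb P_N^E$-measure $4\delta+o(1)$, the four values of $f$ therefore differ by at most $2\delta$. Since $D>0$ has a distribution independent of $N$, letting $\delta\to0$ proves (9).

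We now interpret $\kappa_0$ on whole leaves. For a $\sigma$-finite measure $\rho=F\cdot(q_1\times q_2)$, define its cross-ratio by
$$\kappa_\rho\big((u,v),(u',v')\big)=\frac{F(u,v')F(u',v)}{F(u,v)F(u',v')}.$$
Up to $\rho\times\rho$-null sets, this does not depend on $q_1,q_2$: passing to dominating reference measures multiplies $F$ by a product function, which cancels. It is also unchanged by scaling $\rho$. Restricting $\rho$ to a set multiplies the cross-ratio by the indicator that $(u,v')$ and $(u',v)$ both lie in that set.

Apply this to $\rho=(\Phi_x)_*m_x$. The function $\kappa_0(g^{-k}y,g^{-k}z)$ is the cross-ratio of the restriction to the atom of $\xi_{-k}$. Hence
$$\kappa(y,z)=\lim_{k\to\infty}\kappa_0(g^{-k}y,g^{-k}z)$$
exists almost everywhere for every $\mathbb P_N$, and equals the cross-ratio of the leafwise measure. It is $g\times g$-invariant, and $\kappa_0\in\{0,\kappa\}$ holds $\mathbb P_0$-almost everywhere. For $0<\varepsilon<1$, (9) gives
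$$\mathbb P_0^E\{|\kappa-1|>\varepsilon\}=\mathbb P_N^E\{|\kappa-1|>\varepsilon\}\le\mathbb P_N^E\{|\kappa_0-1|>\varepsilon\}\to0.$$
By invariance and the last assertion of Lemma 2, $\kappa=1$ almost everywhere for every $\mathbb P_N$, $N\in\mathbb Z$.

Thus, for almost every $x$,
$$F(u,v')F(u',v)=F(u,v)F(u',v')$$
almost everywhere where the right side is positive. Exchanging $v$ and $v'$ gives the same identity where the left side is positive. So it holds almost everywhere. Fixing a typical $(u',v')$ with $F(u',v')>0$, we conclude that $(\Phi_x)_*m_x=\rho_1\times\rho_2$ for $\sigma$-finite measures $\rho_i$ on $W^i(x)$.

### Step 5. Identification of the factors

For $y\in W(x)\cap X$, consider the injective holonomies
$$\mathsf h_1(w)=[x,w]\ \text{ on }W^1(y)\cap X,\qquad\mathsf h_2(w)=[w,x]\ \text{ on }W^2(y)\cap X.$$
On $\xi_{-k}(x)$, the partitions $g^k\xi^i$ are the partitions into coordinate slices. By Fubini's theorem, their conditional measures are normalized restrictions of $\rho_i$. Letting $k\to\infty$ gives $(\mathsf h_i)_*m^i_y\propto\rho_i$ for $m_x$-almost every $y$.

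For such $y$, almost every $\Phi_x(w)$ has the form $(\mathsf h_1w_1,\mathsf h_2w_2)$. Uniqueness of brackets forces $(w_1,w_2)=\Phi_y(w)$. Thus
$$\Phi_x=(\mathsf h_1\times\mathsf h_2)\circ\Phi_y\qquad m_x\text{-almost everywhere}.\tag{10}$$
Since $m_y\propto m_x$, it follows that $(\Phi_y)_*m_y\propto m^1_y\times m^2_y$. This measurable condition holds for $m_x$-almost every $y$ and $\mu$-almost every $x$, hence $\mu$-almost everywhere. So (ii) implies (iii). The converse is immediate. ∎

## 4. Proof of Theorem A

(a) Choose $n$ positive on $I$, and apply (1) with $\mathcal F^I$ in place of $\mathcal F$. For $\chi\notin I$, the foliation $\mathcal F^I\vee\mathcal W^\chi$ has dimension zero. Therefore
$$h_\mu(\alpha(n)\mid\mathcal F^I\vee\eta)=\sum_{\chi\in I}h_\mu(\alpha(n)\mid\mathcal F\vee\mathcal W^\chi\vee\eta).$$
The same holds for $J$ and $K$. So condition (i) of Theorem B holds for $\mathcal F^I,\mathcal F^J,\mathcal F^K$. Lemma 2 and Theorem B give the bracket and the product formula.

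Suppose $x,y$ both satisfy the product formula and lie in one leaf and one atom of $\eta$. Both coordinates of $\Phi_y$ lie in $X$ almost everywhere, so (10) holds. Hence
$$(\mathsf h_1)_*m_y^J\times(\mathsf h_2)_*m_y^K\propto m_x^J\times m_x^K,$$
and the corresponding factors are proportional.

(b) Choose $n'\in\mathbb Z^d$ so that the ratios $\lambda(n')/\lambda(n)$, $\lambda\in\chi$, differ for different $\chi\in I$. Order $I$ by these ratios. Every interval in this order is complete, since it is cut out by $n$ and two integer combinations of $n,n'$. Apply (a) successively to
$$\{\chi_i,\dots,\chi_l\}=\{\chi_i\}\sqcup\{\chi_{i+1},\dots,\chi_l\}.\qquad∎$$

## 5. Proof of Theorem C

We follow the principle of Katok and Spatzier [KSp]: the shape of $m_x^\chi$ is constant along other foliations, so it carries no entropy, and repeated shapes produce symmetries. Here shapes are defined only modulo a noncompact group. We handle this with a cross-section for that group.

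### 5.1. Choice of two elements

By (F2), zero entropy along $\mathcal W^{-\chi}$ means that its leafwise measures are Dirac masses. So the hypothesis does not depend on $n$.

Choose $t_0\in\ker\chi\subset\mathbb R^d$ on no other Lyapunov hyperplane, and let $J=\{\chi':\chi'(t_0)<0\}$. Choose $a,b$ near $t_0$, with $\chi(a)<0<\chi(b)$, so that all coarse exponents other than $\pm\chi$ keep their signs and
$$|\lambda(a)|<|\lambda'(a)|\qquad\text{for }\lambda\in\chi,\ \lambda'\in\chi'\in J.\tag{11}$$

Almost every element of an ergodic $\mathbb R^d$-action is ergodic [PS]. So we can take $a,b$ ergodic for the suspension action on $(M\times\mathbb R^d)/\mathbb Z^d$. Replace $\alpha$ by the action of the free abelian group $\mathbb Z^d+\mathbb Za+\mathbb Zb$ on the suspension. Its coarse leaves lie in the copies of $M$ and have the same leafwise measures as before.

We may thus assume that $a,b$ are ergodic elements of the action and that $\mu$ is nonatomic. We identify group elements with the maps they define, and write $\mathcal W^I$ for $\mathcal F^I$.

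The sets $J$ and $J\cup\{\chi\}$ are complete, and the stable foliation of $a$ is $\mathcal W^s_a=\mathcal W^{J\cup\{\chi\}}$. The coarse exponents negative on $b$ are those of $J$ and possibly $-\chi$. By (1) and the hypothesis,
$$h_\mu(b)=h_\mu(b^{-1})=h_\mu(b^{-1}\mid\mathcal W^J).\tag{12}$$

### 5.2. Normal forms

We use the theorem of Kalinin and Sadovskaya [KS, Theorem 2.5 and Corollary 2.4]. It gives a measurable family of smooth diffeomorphisms $H_x:W^s_a(x)\to T_xW^s_a(x)$, with $H_x(x)=0$ and $D_xH_x=\mathrm{Id}$, for which the following maps are sub-resonance polynomials:

- $H_y\circ H_x^{-1}$, for $y\in W^s_a(x)$;
- $H_{fx}\circ f\circ H_x^{-1}$, for each element $f$ of the action.

Sub-resonance means that, when each Oseledets coordinate is given weight $|\lambda(a)|$, each component has weighted degree at most its own weight. Constant terms are allowed.

Identify $E^\chi(x)$ with $\mathbb R^r$ by a measurable Oseledets basis, with functionals $\lambda_1,\dots,\lambda_r$. Let $q_x:W^s_a(x)\to\mathbb R^r$ be the $E^\chi$-component of $H_x$. Give the coordinate $v_i$ weight $w_i=\lambda_i(b)$. These weights are proportional to $|\lambda_i(a)|$.

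Let $\mathcal V_{\le t}$ and $\mathcal V_{<t}$ denote the polynomials of weighted degree at most $t$ and less than $t$. Put $\mathcal V=\mathcal V_{\le\max w_i}$. Let $G$ be the Lie group of polynomial automorphisms $P$ with $v_i\circ P\in\mathcal V_{\le w_i}$ for all $i$, and let $G_0$ be the stabilizer of $0$. The action $\varphi\mapsto\varphi\circ P^{-1}$ embeds $G$ as a closed subgroup of $GL(\mathcal V)$. Write $|P|=\max(\|P\|,\|P^{-1}\|)$ in this representation.

By (11), the $E^\chi$-component of a sub-resonance map depends only on the $E^\chi$-variables. Therefore
$$q_{fx}\circ f=c(f,x)\circ q_x,\qquad q_y=\theta(y,x)\circ q_x\quad(y\in W^s_a(x)\cap X),\tag{13}$$
where $c$ is a $G_0$-valued cocycle and $\theta(y,x)\in G$.

**Lemma 4.** *Let $f=b$ or $f=a^{-1}$, and let $\delta_f=\operatorname{diag}(e^{\lambda_i(f)})$. For every $\varepsilon>0$ there are sets $\Lambda$ of measure arbitrarily close to one, and constants $C$, such that*
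$$|c(f^N,x)^{-1}\delta_f^N|\le Ce^{\varepsilon N}\qquad(N\ge0;\ x,f^Nx\in\Lambda).$$

*Proof.* The functions $\varphi\circ q_x$, $\varphi\in\mathcal V$, are determined by their jets at $x$ of a fixed large order. They form an invariant subbundle of the jets of functions on $W^s_a(x)$ at $x$. That jet bundle is a quotient of the jet bundle of $M$, on which $f$ acts continuously. Thus the cocycle on $\mathcal V$ is measurably conjugate to a bounded cocycle with bounded inverse. Oseledets' theorem applies to it and to its invariant subquotients. On Lusin sets, the two norms are comparable.

Put $\omega=\lambda_i(f)/w_i>0$, which is independent of $i$. Refine the weight filtration by order of vanishing at $0$. On the resulting quotients, $c$ acts through its linear part $Df|E^\chi$. Hence all growth rates of $\varphi\mapsto\varphi\circ c(f^N,x)$ on $\mathcal V_{\le t}/\mathcal V_{<t}$ equal $\omega t$.

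Write $c=c(f^N,x)$. On suitable sets $\Lambda$, we obtain two estimates for $\|\varphi\|\le1$.

- If $\varphi\in\mathcal V_{\le t}$, then $\|\varphi\circ c\|\le Ce^{N(\omega t+\varepsilon)}$.
- The terms of weight $t$ in $\varphi\circ c^{-1}$ have size at most $Ce^{N(-\omega t+\varepsilon)}$, as one sees by working modulo $\mathcal V_{<t}$.

Composition with $\delta_f^N$ multiplies terms of weight $t$ by $e^{N\omega t}$. The two estimates therefore bound composition with $\delta_f^{-N}c$ and with $c^{-1}\delta_f^N$, respectively. ∎

**Lemma 5.** *For almost every $x$, the map $q_x$ vanishes on $W^J(x)$ and restricts to a diffeomorphism $W^\chi(x)\to\mathbb R^r$.*

*Proof.* Use return times $N$ of $x$ under $a$ to a Lusin set. Write $\delta=\delta_{a^{-1}}$. Lemma 4 gives $c(a^N,x)=P_N\delta^{-N}$, with $P_N\in G_0$ and $|P_N|\le Ce^{\varepsilon N}$. Thus
$$q_x(w)=\delta^NP_N^{-1}q_{a^Nx}(a^Nw).$$
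For $w\in W^J(x)$ and small $\varepsilon$, the right side tends to zero by (11).

At points $x'$ of the Lusin set, $q_{x'}|W^\chi(x')$ is a diffeomorphism between neighbourhoods of $x'$ and $0$ of uniform size. The maps $a^N$ and $P_N\delta^{-N}$ eventually send any given compact subsets of $W^\chi(x)$ and $\mathbb R^r$ into these neighbourhoods. The displayed identity then shows that $q_x|W^\chi(x)$ is a bijective local diffeomorphism. ∎

Define the *shape* $\sigma_x$ to be the class of $(q_x)_*m_x^\chi$ in the standard Borel space $\mathcal M$ of nonzero Radon measures on $\mathbb R^r$ modulo scalars.

By (13) and Lemma 5, $q_y$ is constant on $W^J(w)$ for every $w\in W^s_a(y)\cap X$. By Theorem A, holonomy along $\mathcal W^J$ preserves the measures $m^\chi$ up to scalars. Consequently
$$\sigma_{fx}=c(f,x)\sigma_x,\qquad\sigma_y=\theta(y,x)\sigma_x\quad(y\in W^s_a(x)\cap X).\tag{14}$$
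If $y\in W^J(x)$, then $\theta(y,x)\in G_0$. So the orbit $G_0\sigma_x$ is constant along $\mathcal W^J$.

### 5.3. A factor of small entropy determines the shape

For a $b$-invariant measurable partition $Z$, let $h(Z)$ be the entropy of the corresponding factor. If $T=b^{\pm1}$ and $\zeta$ is increasing for $T$, with $H(T^{-1}\zeta\mid\zeta)<\infty$, then
$$H(T^{-1}\zeta\mid\zeta)-h(Z)\le H(T^{-1}\zeta\mid\zeta\vee Z)\le h_\mu(b)-h(Z).\tag{15}$$
The right inequality follows from the Abramov–Rokhlin formula. For the left, use [BRW, §6.1, (6) and (10)]: every finite partition $\mathcal P$ satisfies
$$H(T^{-1}\zeta\mid\zeta)\le h_\mu(T,\mathcal P)+H\Big(T^{-1}\zeta\ \Big|\ \zeta\vee\bigvee_{j\in\mathbb Z}T^j\mathcal P\Big).$$
Then let $\mathcal P$ increase to $Z$.

**Lemma 6.** *There are $b$-invariant measurable partitions $Z$, with $h(Z)$ arbitrarily small, such that on a conull set $y\in Z(x)$ implies $\sigma_y\in G_0\sigma_x$.*

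*Proof.* Kechris [Ke] proved that every Borel action of a locally compact second countable group has a complete lacunary section. For $G_0$ acting on $\mathcal M$, this is a Borel set $\Sigma$ meeting every orbit, together with a neighbourhood $\Omega$ of the identity such that
$$\Omega\sigma\cap\Sigma=\{\sigma\}\qquad(\sigma\in\Sigma).$$

Let $\zeta$ be given by (F2) for $\mathcal W^J$ and $b^{-1}$. Using a section of $\zeta$ and measurable selection, choose $\tau(x)\in\Sigma\cap G_0\sigma_x$ constant on atoms of $\zeta$. Write $\tau(x)=\gamma(x)\sigma_x$, with $\gamma(x)\in G_0$ measurable. Then
$$\tau(x)=Q_N(x)\tau(b^Nx),\qquad Q_N(x)=\gamma(x)\,c(b^N,x)^{-1}\gamma(b^Nx)^{-1}.$$

For $P$ in a compact subset of $G_0$, the elements $\delta_b^{-N}P\delta_b^N$, $N\ge0$, stay bounded, by the definition of $G$. Fix $\varepsilon>0$. Restricting Lemma 4 to a set where $\gamma$ is bounded, we find a positive-measure set $\Lambda$ such that
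$$|Q_N(x)\delta_b^N|\le Ce^{\varepsilon N}\qquad(x,b^Nx\in\Lambda).$$

The set $\{P\in G_0:|P|\le L\}$ can be divided into $O(L^A)$ Borel cells, where $A=2(\dim\mathcal V)^2$, so that $P'P^{-1}\in\Omega$ whenever $P,P'$ lie in one cell. Indeed, $\|P'P^{-1}-\mathrm{Id}\|\le L\|P'-P\|$, so matrix cubes of side a small multiple of $1/L$ suffice.

Take $B\subset\Lambda$ of small positive measure, with first return time $R$ under $b$. Define a countable partition $\mathcal P$ as follows. One atom is $X\setminus B$. On $B$, record $R(x)$ and the cell containing $Q_{R(x)}(x)\delta_b^{R(x)}$, using $L=Ce^{\varepsilon R(x)}$.

Kac's formula gives $\int_BR\,d\mu=1$. A positive integer random variable of mean $t$ has entropy at most $1+\log t$. Therefore
$$H(\mathcal P)\le H(\{B,X\setminus B\})+\mu(B)\big(C'-\log\mu(B)\big)+A\varepsilon,$$
with $C'$ independent of $B$. Choosing first $\varepsilon$ and then $B$, we can make $H(\mathcal P)$ arbitrarily small.

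Suppose $x,x'\in B$ lie in one atom of $\mathcal P$ and $\tau(b^Rx)=\tau(b^Rx')$. Then
$$\tau(x')=Q_R(x')Q_R(x)^{-1}\tau(x)\in\Omega\tau(x),$$
so $\tau(x')=\tau(x)$. Thus, given $\mathcal P$, the value of $\tau$ at a visit to $B$ determines its value at the previous visit.

Let $Y=\bigvee_{j\in\mathbb Z}b^j\mathcal P$. Let $Z$ record $Y$ and the values $\tau(b^jx)$ at all times $j$ with $b^jx\in B$. By (14), $Z$ determines $G_0\sigma_x$.

The partition $\zeta$ determines $\tau(b^jx)$ for all $j\ge0$. Together with $Y$, it determines the values at all earlier visits too. Hence $\zeta\vee Z=\zeta\vee Y$. By (15) and (12),
$$h_\mu(b)-h(Z)\ge H(b\zeta\mid\zeta\vee Z)=H(b\zeta\mid\zeta\vee Y)\ge h_\mu(b)-H(\mathcal P).$$
So $h(Z)\le H(\mathcal P)$. ∎

### 5.4. The measure lives on one orbit

Let $A_x\subset G$ be the stabilizer of $\sigma_x$. It is a closed subgroup depending measurably on $x$. If $y\in W^\chi(x)\cap X$ and $\sigma_y=P\sigma_x$ with $P\in G_0$, then $\theta(y,x)^{-1}P\in A_x$ by (14). This element sends $0$ to $q_x(y)$. Thus, on a conull set,
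$$y\in W^\chi(x)\cap Z(x)\quad\Longrightarrow\quad q_x(y)\in A_x\cdot0.\tag{16}$$

Let $G_+$ be the normal unipotent subgroup of $G$ acting trivially on all the graded pieces $\mathcal V_{\le t}/\mathcal V_{<t}$ of $\mathcal V$. Let $U_x$ be the identity component of $A_x\cap G_+$. We claim that $A_x\cdot0$ is a countable union of $U_x$-orbits.

Use Gothic letters for Lie algebras, and consider the cocycle $\operatorname{Ad}c(b,x)$. On $\mathfrak g/\mathfrak g_0\cong E^\chi$ its exponents are positive. On
$$\mathfrak g/\mathfrak g_+\subset\bigoplus_t\operatorname{End}(\mathcal V_{\le t}/\mathcal V_{<t})$$
they are zero, because each graded piece has a single exponent by the proof of Lemma 4. The invariant bundle
$$\mathfrak a_x/(\mathfrak a_x\cap\mathfrak g_0+\mathfrak a_x\cap\mathfrak g_+)$$
is a subquotient of both, so it vanishes. Hence $U_x\cdot0$ is open in the homogeneous space $A_x\cdot0$. Since $U_x$ is normal in $A_x$, all its orbits there are open. The claim follows.

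Orbits of connected unipotent linear groups are closed [CG, §3.1]. Evaluation embeds $\mathbb R^r$ equivariantly in $\mathcal V^*$, so
$$O(x)=\{w\in W^\chi(x):q_x(w)\in U_x\cdot0\}$$
is a closed submanifold of $W^\chi(x)$. By (14) and normality of $G_+$, these submanifolds form an invariant partition.

Take $\xi$ from (F2) for $\mathcal W^\chi$ and $b$, and put $\xi'(x)=\xi(x)\cap O(x)$. This partition is measurable. Indeed, if $s$ is a section of $\xi$, its atoms are determined by $s(x)$ and the distances from the closed set $q_{s(x)}(O(x))$ to the rational points of $\mathbb R^r$. Also $b^{-N}\xi'=\xi'\vee b^{-N}\xi$ for $N\ge0$.

By (16) and the claim, each atom of $\xi\vee Z$ contains countably many atoms of $\xi'\vee Z$. Lemma 1 and (15) give
$$H(b^{-1}\xi\mid\xi')\ge H(b^{-1}\xi\mid\xi'\vee Z)=H(b^{-1}\xi\mid\xi\vee Z)\ge H(b^{-1}\xi\mid\xi)-h(Z).$$
The partition $\xi'$ does not depend on $Z$, and $h(Z)$ is arbitrarily small. So $H(b^{-1}\xi\mid\xi')=H(b^{-1}\xi\mid\xi)$. By the chain rule,
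$$H(b^{-N}\xi\mid\xi')=H(b^{-N}\xi\mid\xi)<\infty\qquad(N\ge1).$$
Thus $\xi'$ is conditionally independent of every $b^{-N}\xi$, given $\xi$. These partitions increase to points, so $\xi'=\xi$ modulo null sets. By invariance, $m_x^\chi$ is carried by $O(x)$.

The group $U_x$ acts smoothly and transitively on $O(x)$ and preserves $m_x^\chi$ up to scalars. Convolving $m_x^\chi$ with a smooth compactly supported probability density on $U_x$ gives a smooth measure that is a multiple of $m_x^\chi$. Its density is everywhere positive by transitivity. This proves the first assertion of Theorem C.

### 5.5. The entropy formula

Return to the original action. Since $O(x)=\operatorname{supp}m_x^\chi$, the bundle $T_xO(x)$ is invariant. It therefore splits along the Oseledets spaces, with almost surely constant dimensions $k_\lambda$.

Let $g=\alpha(n)$ with $\chi(n)>0$, and take $\xi$ from (F2) for $\mathcal W^\chi$ and $g$. Normalize $m_x^\chi$ to have density one at $x$ relative to Riemannian volume on $O(x)$. Put $u(x)=\log m_x^\chi(\xi(x))$. Change of variables gives
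$$I(g^{-1}\xi\mid\xi)(x)=\log|\det(Dg|T_xO(x))|+u(x)-u(gx).$$
Taking Birkhoff averages, as in Lemma 1, yields $h_\mu(g\mid\mathcal W^\chi)=\sum_{\lambda\in\chi}k_\lambda\lambda(n)$. ∎

### 5.6. Proof of Corollary D

Theorem C applies to every coarse exponent, and (1) gives the entropy formula. The identity $h_\mu(\alpha(n))=h_\mu(\alpha(-n))$ gives $\sum k_\lambda\lambda=0$.

Under the additional assumptions, the subfamily with multiplicities $k_\lambda$ is nonempty, so it is the whole family. There is then no zero functional, and $k_\lambda=\dim E_\lambda$ for every $\lambda$.

Take $n$ outside the Lyapunov hyperplanes. The measure $\mu$ is hyperbolic for $\alpha(n)$ and satisfies Pesin's entropy formula for both $\alpha(n)$ and its inverse. By Ruelle's inequality, so does almost every ergodic component. A hyperbolic ergodic measure satisfying both formulas is absolutely continuous [Le]. Hence $\mu$ is absolutely continuous. ∎
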